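# The exact Weyl multipliers for rearranged trigonometric and Walsh series

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve two problems posed by Ul'yanov in 1964. For both the trigonometric and the Walsh system, $\log^2 n$ is the exact Weyl multiplier for rearrangements, and a nondecreasing sequence $w$ is a Weyl multiplier for unconditional almost everywhere convergence if and only if $\sum \frac{\log n}{n\,w(n)}<\infty$. The main step is to construct a polynomial of degree at most $N$, bounded by $1$, whose rearranged partial sums reach $c\log N$ on a set of fixed measure. The best previous bound was $c\sqrt{\log N}$. We also show that Dini's condition is the exact smoothness condition for unconditional almost everywhere convergence, find the exact multiplier in Kolmogorov's rearrangement problem for bounded systems, and answer a question of Kashin.

## 1. Introduction

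Throughout, $(\chi_n)$ is one of two systems:

- the trigonometric system $\chi_n(x)=e^{2\pi \mathrm{i}nx}$ on $\mathbb G=\mathbb T=\mathbb R/\mathbb Z$;
- the Walsh system $\chi_n(x)=(-1)^{\sum n_jx_j}$, where $n=\sum n_j2^j$ in binary, on $\mathbb G=\mathbb F_2^{\mathbb N}$.

Let $w$ be a positive nondecreasing sequence. It is an *RC-multiplier* (a Weyl multiplier for rearrangements) if $\sum b_j\chi_{\sigma(j)}$ converges a.e. for every permutation $\sigma$ whenever $\sum|b_j|^2w(j)<\infty$. It is a *UC-multiplier* (a Weyl multiplier for unconditional convergence) if every rearrangement of $\sum a_n\chi_n$ converges a.e. whenever $\sum|a_n|^2w(n)<\infty$.

Kolmogorov announced in 1926, and Zahorski proved in 1960, that the Fourier series of an $L^2$ function can be rearranged to diverge a.e. In 1964 Ul'yanov [14] asked for the optimal RC-multiplier, and for a characterization of the UC-multipliers, of the trigonometric and Walsh systems. Both problems are recorded as open in the 2026 papers [6, 7].

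### Previous results

For every orthonormal system, $\log^2n$ is an RC-multiplier by the Menshov–Rademacher theorem. Likewise, the condition $\sum\frac{\log n}{nw(n)}<\infty$ suffices for a UC-multiplier, by work of Orlicz [11] and Tandori [13]. No better upper bounds were known for our two systems.

The best lower bounds were smaller by a factor $\log n$. They say that no $w(n)=o(\log n)$ is an RC-multiplier, and that every UC-multiplier satisfies $\sum\frac1{nw(n)}<\infty$. For the Walsh system they are due to Bochkarev [1, 2] and Nakata [10]. For the trigonometric system they are due to Karagulyan [5], following work of Tandori, Móricz, Nakata and Galstyan surveyed there.

The gap reflects a finite problem. For a rearranged polynomial of degree $N$ and $L^2$ norm one, the maximal partial sum was known to reach only $c\sqrt{\log N}$ on a set of fixed measure. Karagulyan [5], using an example of Demeter [4], showed that its $L^2$ norm can be $c\log N$, and Lewko [9] proved the Walsh analogue. In those examples the norm is spread over about $\log N$ different heights, so they give no better divergence theorem. Karagulyan [5] asked whether $\sqrt{\log N}$ is an upper bound in weak $L^2$.

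### New results

We write $\mu$ for the probability measure on the space under consideration. The letters $c,C$ denote positive absolute constants which may change from line to line.

**Theorem 1.** *For both systems and every $N\ge2$, there are a polynomial $f=\sum_{n=1}^Na_n\chi_n$ with $\|f\|_\infty\le1$ and a permutation $\sigma$ of $\{1,\dots,N\}$ such that*
$$
\mu\Big\{\max_{q\le N}\Big|\sum_{j\le q}a_{\sigma(j)}\chi_{\sigma(j)}\Big|\ge c\log N\Big\}\ge c .
$$

The order $\log N$ is optimal by the Menshov–Rademacher inequality. Theorem 1 leads to the solution of both of Ul'yanov's problems.

**Theorem 2.** *For both systems, a positive nondecreasing sequence $w$ is*

*(a) an RC-multiplier if and only if $\liminf_{n\to\infty} w(n)/\log^2n>0$;*

*(b) a UC-multiplier if and only if $\displaystyle\sum_n\frac{\log n}{n\,w(n)}<\infty$.*

*When either condition fails, the counterexample can be taken to be a rearranged Fourier series of a continuous function on $\mathbb G$, with partial sums unbounded a.e.*

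For example, $\log^2n\,\log\log n$ is not a UC-multiplier. The theorem also holds for the full real and complex trigonometric systems (see Section 7).

A *modulus of continuity* is a continuous, nondecreasing, subadditive function $\omega$ with $\omega(0)=0$. Let $H^\omega$ be the class of real functions on $\mathbb T$ satisfying $|f(x)-f(y)|\le C_f\,\omega(|x-y|)$.

**Theorem 3.** *Every rearrangement of the Fourier series of every $f\in H^\omega$ converges a.e. if and only if $\int_0^1\omega(t)\,dt/t<\infty$.*

Kolmogorov's rearrangement problem asks whether every orthonormal system has *some* ordering in which all square-summable series converge a.e. Lewko [9] recently answered it negatively. For uniformly bounded systems of $N$ functions, Bourgain [3] had found an ordering with maximal norm $O(\log\log N)$. Lewko matched this in $L^2$, but obtained only $\sqrt{\log\log N}$ on a set of fixed measure. Combining Theorem 1 with his combinatorial lemma closes this gap.

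**Theorem 4.** *(a) For every large $N=2^d$ there is a $\{\pm1\}$-valued orthonormal system $\phi_1,\dots,\phi_N$ such that every permutation $\tau$ admits real coefficients with $\sum a_n^2\le1$ and*
$$
\mu\Big\{\max_q\Big|\sum_{j\le q}a_{\tau(j)}\phi_{\tau(j)}\Big|\ge c\log\log N\Big\}\ge c.
$$
*(b) For positive nondecreasing $w$, the following are equivalent.*

- *Every uniformly bounded orthonormal system $(\phi_n)$ has a permutation $\tau$ such that $\sum a_{\tau(j)}\phi_{\tau(j)}$ converges a.e. whenever $\sum|a_n|^2w(n)<\infty$.*
- *$\liminf_{n\to\infty} w(n)/(\log\log n)^2>0$.*

Finally, Kashin asked (see [5, §1]) whether the left side of the next inequality is $o(N\log^2N)$, uniformly over all orthonormal systems. It is not.

**Theorem 5.** *For every large $N=2^n$ there is a $\{\pm1\}$-valued orthonormal system with*
$$
\iint\max_{q\le N}\Big|\sum_{j\le q}\phi_j(x)\phi_j(y)\Big|^2d\mu(x)\,d\mu(y)\ge cN\log^2N .
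$$

The convergence halves of Theorems 2–4 are known. The lower bounds and divergence statements are new.

### The idea

Lewko's Walsh example has a maximal function of height about $4^kL$ on sets $E_k$ of measure about $16^{-k}$, for $0\le k<L\asymp\log N$. We make all these heights equal.

Let $A(x)$ be a matrix over $\mathbb F_2$ depending affinely on $x$. We multiply the example by the Fourier transform in $(\xi,\eta)$ of $(-1)^{\xi\cdot A(x)\eta}$. This preserves $L^2$ norms and disjointness of spectra, and it multiplies the height above $x$ by $2^{\dim\ker A(x)}$. We therefore need a matrix whose nullity on $E_k$ decreases linearly in $k$. To keep $\log N\asymp L$, its size must be $O(L)$. Section 3 constructs such a matrix.

## 2. Notation

The *spectrum* of a function on a compact abelian group is the support of its Fourier transform. A *block sequence* is a finite sequence $F=(f_1,\dots,f_K)$ of complex polynomials with pairwise disjoint spectra. Put
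$$
S_qF=\sum_{j\le q}f_j\quad(0\le q\le K),\qquad F^*=\max_q|S_qF|,\qquad \|F\|=\Big(\sum_j\|f_j\|_2^2\Big)^{1/2}.
$$
Listing the terms of $f_1$, then those of $f_2$, and so on, gives a rearranged polynomial whose maximal partial sum is at least $F^*$.

We use two standard facts. The Menshov–Rademacher inequality [8] gives
$$
\|F^*\|_2\le C\log N\,\|F\| \tag{1}
$$
if $F$ involves at most $N\ge2$ frequencies. The Paley–Zygmund inequality gives, for $g\ge0$ and $a>0$,
$$
\|g\|_1\ge a,\quad\|g\|_2\le Ka\quad\Longrightarrow\quad\mu\{g\ge a/2\}\ge(2K)^{-2}. \tag{2}
$$

## 3. A matrix of linear size with prescribed nullity

Write $\operatorname{null}M=\dim\ker M$. For $0\le k<L$, let $\nu_k$ be the uniform distribution on
$$
\{u=(u_0,\dots,u_{L-1})\in\mathbb F_2^L:\ u_0=\dots=u_{k-1}=0,\ u_k=1\}.
$$

**Lemma 6.** *Let $L=m^5$, where $m$ is a sufficiently large power of $2$. There are an integer $d$ and a square matrix $M(u)$ over $\mathbb F_2$, of size at most $3L$ and with entries affine in $u$, such that*
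$$
\nu_k\{u:\operatorname{null}M(u)=d-k\}\ge\tfrac14\qquad(0\le k<L).
$$

*Proof.* Put
$$
B=m^3,\qquad s=\log_2(m^6),\qquad t=\log_2(2B),\qquad h=(2s+1)B .
$$
Set $u_i=0$ for $i<0$. For $0\le a\le L$ define the window $W_{a,r}=(u_{a-r},\dots,u_{a-1})$.

The matrices defined below do not depend on $k$. To compute their nullities, fix $k$ and let $u$ have law $\nu_k$. If $a\le k$, then $W_{a,r}=0$. If $a>k$, then $W_{a,r}$ either contains $u_k=1$ or consists of $r$ independent uniform bits. In both cases it vanishes with probability at most $2^{-r}$.

Call $u$ *typical* if $W_{a,s}\ne0$ for all $a\in(k,L]$, and $W_{a,t}\neq0$ for all multiples $a$ of $B$ in $(k,L]$. Then
$$
\nu_k\{u\text{ is not typical}\}\le \frac{L}{m^6}+\frac{m^2}{2B}=\frac3{2m}. \tag{3}
$$
Assume from now on that $u$ is typical.

**Step 1: jumps of height $B$.** For $a$ divisible by $B$, let $U_a$ be the diagonal matrix of size $2B$ with entries $1+\lambda\cdot W_{a,t}$, indexed by $\lambda\in\mathbb F_2^t$. A nonzero vector has inner product $1$ with exactly half of all $\lambda$. Hence
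$$
\operatorname{null}U_a=B\cdot\mathbf 1_{k<a}. \tag{4}
$$

**Step 2: interpolating between jumps.** We use the standard encoding of a branching program by a determinant (compare [15]). For $0\le a<a'\le L$, let $T_{a,a'}$ be the matrix of the $2s+1$ homogeneous equations
$$
p_i=(1+u_{a-i})p_{i-1},\qquad q_i=(1+u_{a'-i})q_{i-1}\quad(1\le i\le s),\qquad v=p_s+q_s
$$
in the $2s+1$ unknowns $v,p_1,\dots,p_s,q_1,\dots,q_s$, where $p_0=q_0=v$.

All unknowns are determined by $v$. By typicality, $p_s=\mathbf 1_{a\le k}\,v$ and $q_s=\mathbf 1_{a'\le k}\,v$. The last equation therefore gives $\operatorname{null}T_{a,a'}=\mathbf 1_{a\le k<a'}$.

For $0\le j<m^2$ let $V_j(u)=\bigoplus_{r=1}^BT_{jB,\,jB+r}$. This matrix has size $h$ and involves only the $u_i$ with $i<(j+1)B$. Moreover,
$$
\operatorname{null}V_j(u)=\begin{cases}(j+1)B-k,& j=\lfloor k/B\rfloor,\\ 0,&\text{otherwise.}\end{cases} \tag{5}
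$$

**Step 3: packing.** The direct sum of the $V_j$ has size $m^2h\asymp L\log L$, which is too large. Instead we place them on $m$ different diagonals of one matrix of size $2mh$.

For $0\le b<m$ put $\delta_b=u_{(b+1)mB-1}$. Let $P$ be the $2m\times2m$ block matrix, with blocks of size $h$ indexed from $0$, defined as follows. For $0\le b<m$ and $0\le i<2m-b$, set
$$
P_{i,i+b}=\begin{cases}V_{bm+i}(u)+(1+\delta_b)V_{bm+i}(0),& i<m,\\ \delta_bI,& i\ge m.\end{cases}
$$
All other blocks are zero. The entries of $P$ are affine in $u$. The $b$-th block diagonal has two properties:

- If $k\ge(b+1)mB$, it vanishes, because $\delta_b=0$ and $V_{bm+i}(u)=V_{bm+i}(0)$.
- If $\delta_b=1$, it reads $V_{bm}(u),\dots,V_{bm+m-1}(u),I,\dots,I$.

Now let $j=\lfloor k/B\rfloor$ and $b=\lfloor j/m\rfloor$. The bit $\delta_b$ is either $u_k$ or a uniform bit, so
$$
\nu_k\{\delta_b=1\}\ge\tfrac12. \tag{6}
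$$
Suppose that $\delta_b=1$. The diagonals $0,\dots,b-1$ vanish, so the first $b$ block columns and the last $b$ block rows of $P$ are zero. Deleting them lowers the nullity by $bh$. What remains is a square block upper triangular matrix whose main diagonal is the $b$-th diagonal of $P$.

By (5), all its diagonal blocks other than $V_j(u)$ are invertible. Back substitution identifies its kernel with $\ker V_j(u)$, whatever the blocks above the diagonal may be. Thus
$$
\operatorname{null}P=bh+(j+1)B-k. \tag{7}
$$

**Step 4: assembly.** Define
$$
M=P\ \oplus\ \bigoplus_{j'=1}^{m^2-1}U_{j'B}\ \oplus\ \bigoplus_{b'=1}^{m-1}U_{b'mB}^{\oplus(2s+1)} .
$$
For large $m$, its size is at most $2L+4mh=2L+O(m^4\log m)\le3L$. If $u$ is typical and $\delta_b=1$, then (4) and (7) give
$$
\operatorname{null}M=bh+(j+1)B-k+(m^2-1-j)B+(m-1-b)h=d-k,
$$
where $d=L+(m-1)h$. By (3) and (6), this happens with probability at least $\frac12-\frac3{2m}\ge\frac14$. ∎

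## 4. The lower bound on $\mathbb F_2^n$

The construction in the next lemma is Lewko's [9, Lemma 6]. We include the proof because we need information about each level set.

**Lemma 7.** *There are a block sequence $F$ on $X=\mathbb F_2^{12L}$ with $\|F\|^2=4L$, a linear map $u:X\to\mathbb F_2^L$, and disjoint sets $E_0,\dots,E_{L-1}\subset X$ with $\mu(E_k)=16^{-k}/2$, having the following property. Conditionally on $E_k$, the vector $u$ has law $\nu_k$, and $F^*\ge4^{k-1}L$ with probability at least $1-4/L$.*

*Proof.* We first work with pairs $x,y\in(\mathbb Z/4)^{2L}$, with coordinates indexed from $0$. Let $s(z)=\sin(\pi z/2)$. For each word $a=(a_0,\dots,a_{n-1})\in\{0,1,2,3\}^n$ with $1\le n\le2L$, put
$$
z_j(a)=y_j+\sum_{l\le j}a_lx_{j-l}\pmod 4,\qquad f_a=s(z_{n-1}(a))\prod_{j<n-1}\mathbf 1_{z_j(a)=0}.
$$
The $z_j(a)$ are independent and uniform. Hence $\|f_a\|_2^2=2\cdot4^{-n}$ and $\sum_a\|f_a\|_2^2=4L$.

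Every character occurring in $f_a$ has the form $\mathrm{i}^{\sum_{j<n}h_jz_j(a)}$ with $h_{n-1}$ odd. The coefficients of the $y_j$ in the exponent determine $n$ and the $h_j$. The coefficient of $x_{n-1-l}$ is $h_{n-1}a_l+\dots+h_{n-1-l}a_0$, and these coefficients determine $a_0,a_1,\dots$ in turn. So the $f_a$ have disjoint spectra. Order them lexicographically, with each word before its extensions.

Let $E_k=\{x_j=y_j=0\text{ for }j<k,\ x_k\text{ odd}\}$, and fix a point of $E_k$. Since $x_k$ is invertible, there is a unique word $b$ of length $2L-k$ with
$$
y_{k+j}+\sum_{l\le j}b_lx_{k+j-l}=0\qquad(0\le j<2L-k).
$$
Words of length at most $k$ have $f_a=0$. A word of length $k+j+1$ has $f_a=0$ unless $a_l=b_l$ for all $l<j$. In that case $f_a=s(x_k(a_j-b_j))$, regardless of the last $k$ letters of $a$. If this value is nonzero, then $a$ precedes $b$ exactly when $a_j<b_j$. The sum over all words preceding $b$ is therefore
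$$
4^k\sum_j\ \sum_{0\le r<b_j}s(x_k(r-b_j))=-4^ks(x_k)\,\#\{j:b_j\in\{1,2\}\}.
$$
For fixed $x$, the word $b$ is uniform as $y$ varies, and it has at least $L$ letters. By Chebyshev's inequality, the count is at least $L/4$ with probability at least $1-4/L$.

To pass to $\mathbb F_2^{12L}$, write each of the $4L$ coordinates as $z=\alpha+2\beta+\gamma \pmod 4$, with $\alpha,\beta,\gamma\in\{0,1\}$. This substitution preserves measure. For $h=0,1,2,3$, the function $\mathrm{i}^\gamma \mathrm{i}^{hz}$ equals
$$
\mathrm{i}^\gamma,\qquad \mathrm{i}^\alpha(-1)^{\beta+\gamma},\qquad(-1)^\alpha \mathrm{i}^{-\gamma},\qquad \mathrm{i}^{-\alpha}(-1)^\beta,
$$
respectively. The Walsh spectra of these functions are $\{000,001\}$, $\{011,111\}$, $\{100,101\}$ and $\{010,110\}$, which are disjoint.

Consequently, multiplying every $f_a$ by the product of all $4L$ factors $\mathrm{i}^\gamma$ gives a block sequence $F$ on $X$. Norms and absolute values of partial sums are unchanged. Finally, for $j<L$ let $u_j=x_j\bmod2$. This is linear in the bits, and $u$ has law $\nu_k$ on $E_k$. ∎

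**Proposition 8.** *For every large $n$ there is a block sequence $G$ on $\mathbb F_2^n$ with $\|G\|=1$ and $\|G^*\|_1\ge cn$.*

*Proof.* Take the largest $L$ allowed by Lemma 6 with $24L\le n$. Then $L\ge n/768$. Let $M,d$ be as in Lemma 6 and $F,u,E_k$ as in Lemma 7.

For $x\in X$ put $A(x)=M(u(x))\oplus M(u(x))$. This matrix has size $p\le6L$. For $v,v'\in\mathbb F_2^p$ define
$$
\psi(x,v,v')=2^{-p}\sum_{\xi,\eta\in\mathbb F_2^p}(-1)^{\xi\cdot A(x)\eta+\xi\cdot v+\eta\cdot v'}=\sum_{\eta:\,A(x)\eta=v}(-1)^{\eta\cdot v'} .
$$
Let $H=(h_j)$, where $h_j(x,v,v')=f_j(x)\psi(x,v,v')$. These functions depend on at most $24L$ bits, so we regard them as functions on $\mathbb F_2^n$.

*Spectra.* Since $A$ is affine, $\xi\cdot A(x)\eta=\xi\cdot A(0)\eta+\ell(\xi,\eta)\cdot x$ for some $\ell(\xi,\eta)\in X$. The Fourier coefficient of $h_j$ at $(\theta+\ell(\xi,\eta),\xi,\eta)$ is thus $\pm2^{-p}\hat f_j(\theta)$. The map $(\theta,\xi,\eta)\mapsto(\theta+\ell(\xi,\eta),\xi,\eta)$ is a bijection. Hence $H$ is a block sequence and $\|H\|^2=4L$.

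*Heights.* Let $\kappa=\operatorname{null}A(x)$. By the second formula for $\psi$, we have $|\psi|=2^\kappa$ when $v\in\operatorname{im}A(x)$ and $v'\perp\ker A(x)$. These pairs $(v,v')$ have measure $4^{-\kappa}$.

By Lemmas 6 and 7, on a proportion at least $\frac14-\frac4L\ge\frac18$ of $E_k$ we have both $\kappa=2(d-k)$ and $F^*\ge4^{k-1}L$. For such $x$ and such $(v,v')$,
$$
H^*=|\psi|F^*\ge4^{d-k}\,4^{k-1}L=4^{d-1}L=:\lambda .
$$
This height does not depend on $k$. The set $E=\{H^*\ge\lambda\}$ therefore satisfies
$$
\mu(E)\ge\sum_{k<L}\frac18\cdot\frac{16^{-k}}2\cdot16^{-(d-k)}=16^{-d-1}L,
$$
and so
$$
\lambda\,\mu(E)^{1/2}\ge\frac{L^{3/2}}{16}=\frac L{32}\|H\|. \tag{8}
$$

*Spreading out.* We finish with random translations and signs, as in Stein [12]. Let $R=\lceil1/\mu(E)\rceil\le2/\mu(E)$. Take independent uniform points $z_r\in\mathbb F_2^n$ and signs $\varepsilon_r$, and put
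$$
g_j(z)=R^{-1/2}\sum_{r=1}^R\varepsilon_rh_j(z+z_r).
$$
Then $G=(g_j)$ is a block sequence and $\mathbb E\|G\|^2=\|H\|^2$.

Fix $z$. With probability at least $1-1/e>1/2$, some $z+z_r$ lies in $E$. In that event choose $q$ with $|S_qH(z+z_r)|\ge\lambda$. Averaging over the signs and using convexity gives $\mathbb E_\varepsilon|S_qG(z)|\ge\lambda R^{-1/2}$. By (8),
$$
\mathbb E\|G^*\|_1\ge\tfrac12\lambda R^{-1/2}>\frac L{100}\|H\|\ge\frac L{100}\,\mathbb E\|G\|.
$$
Some outcome thus has $\|G^*\|_1>L\|G\|/100$. It is nonzero, and we normalize it. ∎

## 5. Proof of Theorem 1

We first transfer Proposition 8 to the circle, with only a polynomial increase in degree.

**Lemma 9.** *For both systems and all large $N$, there is a block sequence $F$ with spectrum in $[1,N]$ such that $\|F\|\le1$ and $\|F^*\|_1\ge c\log N$.*

*Proof.* Let $G$ be given by Proposition 8. In the Walsh case, multiply it by $\chi_{2^n}$, where $n$ is maximal with $2^{n+1}\le N$.

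In the trigonometric case, let $r=1$ on $[0,\frac12)$ and $r=-1$ on $[\frac12,1)$. Then $\hat r(h)=0$ for even $h$, and $|\hat r(h)|\le1/|h|$ for odd $h$. For $\xi\in\mathbb F_2^n$ define $r_\xi(\theta)=\prod_jr(\theta_j)^{\xi_j}$ on $\mathbb T^n$. These functions have the same joint distribution as the characters of $\mathbb F_2^n$. Their spectra are disjoint, since that of $r_\xi$ lies in $\{h\in\mathbb Z^n:h\equiv\xi\bmod2\}$.

Put $\langle h\rangle=\prod_j(1+|h_j|)$ and $C_0=\sum_{h\in\mathbb Z}|\hat r(h)|^2(1+|h|)^{1/2}\in[1,\infty)$. Then $\sum_h|\hat r_\xi(h)|^2\langle h\rangle^{1/2}\le C_0^n$. Let $\tilde r_\xi$ be the Fourier projection of $r_\xi$ onto
$$
\Lambda=\{h\in\mathbb Z^n:\langle h\rangle\le(2C_0)^{2n}\}.
$$
It follows that
$$
\|r_\xi-\tilde r_\xi\|_2^2\le2^{-n},\qquad|\Lambda|\le(2C_0)^{4n}\sum_h\langle h\rangle^{-2}\le C^n .
$$

Replace each character in $G$ by the corresponding $\tilde r_\xi$. This gives a block sequence $\tilde G$ on $\mathbb T^n$ with $\|\tilde G\|\le1$. The coefficients of $G$ have $\ell^1$ norm at most $2^{n/2}$, so $\|\tilde G^*\|_1\ge cn-1$.

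For a uniformly random $v\in\{1,\dots,|\Lambda|^2\}^n$, each pair $h\neq h'$ satisfies $h\cdot v=h'\cdot v$ with probability at most $|\Lambda|^{-2}$. We may therefore fix $v$ such that $h\mapsto h\cdot v$ is injective on $\Lambda$. Also $|h\cdot v|<C_1^n$ on $\Lambda$, for an absolute integer $C_1$.

For each $\theta\in\mathbb T^n$, the restriction of $\tilde G$ to the line $t\mapsto\theta+tv$ is then a block sequence on $\mathbb T$ of norm at most $1$. By Fubini's theorem, for some $\theta$ its maximal function has $L^1$ norm at least $cn-1$. Multiply by $\chi_{C_1^n}$, and take $n$ maximal with $2C_1^n\le N$. ∎

The next lemma replaces the $L^2$ normalization by a uniform bound.

**Lemma 10.** *Let $\phi_0,\dots,\phi_{K-1}$ be orthonormal on a probability space, where $K=2^n$ and $n\ge1$. For $J\subset[0,K)$ let $P_J$ be the orthogonal projection onto the span of $\{\phi_j:j\in J\}$, and let $\mathcal Mf=\max_{q<K}|P_{[0,q)}f|$. Suppose that $\|\mathcal Mf_0\|_1\ge A>0$ for some $f_0$ with $\|f_0\|_2\le1$. Then there is $f$ with*
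$$
\|f\|_\infty\le1,\qquad\|\mathcal Mf\|_1\ge\frac{A^2-n}{4n}.
$$

*Proof.* Linearizing the maximum gives disjointly supported functions $g_q$ with $|g_q|\le1$ such that
$$
\|\mathcal Mf_0\|_1=\langle f_0,h\rangle,\qquad h=\sum_qP_{[0,q)}g_q .
$$
Thus $\|h\|_2\ge A$.

For $1\le l\le n$, let $\mathcal L_l$ be the set of dyadic intervals $J\subset[0,K)$ of length $2^{n-l}$ that are the left half of their parent. Write $J'$ for the right half, and $g_{J'}=\sum_{q\in J'}g_q$. Each pair $j<q$ lies in exactly one product $J\times J'$. Hence
$$
h=\sum_{l=1}^nh_l,\qquad h_l=\sum_{J\in\mathcal L_l}P_Jg_{J'},\qquad\|h_l\|_2^2\le\sum_{J\in\mathcal L_l}\|g_{J'}\|_2^2\le1 .
$$
Put $h_{>l}=\sum_{l'>l}h_{l'}$. Expanding $\|h\|_2^2$, we find $l$ with $|\langle h_l,h_{>l}\rangle|\ge(A^2-n)/(2n)$.

For $J\in\mathcal L_l$ let $H_J=P_Jh_{>l}=\sum_{q\in J}P_{J\cap[0,q)}g_q$. With independent random signs,
$$
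\langle h_l,h_{>l}\rangle=\sum_{J\in\mathcal L_l}\langle g_{J'},H_J\rangle=\mathbb E\Big\langle\sum_J\varepsilon_Jg_{J'},\ \sum_J\varepsilon_JH_J\Big\rangle .
$$
Choose signs that maximize the modulus of the last inner product, and put $f=\sum_J\varepsilon_Jg_{J'}$. Then $|f|\le1$, and
$$
\frac{A^2-n}{2n}\le\sum_J\sum_{q\in J}\int|P_{J\cap[0,q)}f|\,|g_q|\,d\mu\le2\|\mathcal Mf\|_1 .\qquad∎
$$

*Proof of Theorem 1.* Order $\chi_1,\dots,\chi_N$ according to the blocks in Lemma 9. Append $\chi_{N+1},\dots,\chi_K$, where $K$ is the power of $2$ in $(N,2N]$. For large $N$, Lemma 10 gives $f$ with $\|f\|_\infty\le1$ and $\|\mathcal Mf\|_1\ge c\log N$.

Replace $f$ by a polynomial of degree less than $2K$, bounded by $3$, with the same coefficients on $[1,K]$. On $\mathbb T$, use the de la Vallée Poussin mean. In the Walsh case, use the conditional expectation on the first $\log_2(2K)$ coordinates. Put the additional terms last in the ordering, and multiply by $\chi_{4K}/3$.

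The result is bounded by $1$ and has spectrum in $[1,12N]$. Its rearranged maximal partial sum has $L^1$ norm at least $c\log N$. Now (1) and (2) prove the theorem for all large degrees. For the finitely many remaining degrees, take $f=\chi_1$ and decrease $c$. ∎

## 6. Adding the contributions of different scales

To characterize UC-multipliers, we need examples of very different degrees to be large at the same partial sum. We insert each new example at every gap of the previous ordering, in the spirit of Tandori's constructions for general systems [13]. Write
$$
F^+=\max_{q\ge0}\operatorname{Re}S_qF\ \ge0 .
$$

**Lemma 11.** *Let $D$ be a large power of $2$, let $\alpha\ge0$, and let $F$ be a possibly empty block sequence with spectrum in $[1,D]$. One can insert into $F$ new blocks, with spectrum in $(D,D^8]$ and with sum bounded in modulus by $\alpha$, so that the resulting block sequence $\tilde F$ satisfies*
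$$
\int\tilde F^+\,d\mu\ge\int F^+\,d\mu+c\,\alpha\log D .
$$

*Proof.* Discard zero blocks, so that $F=(f_1,\dots,f_K)$ with $K\le D$. Let $q(x)$ be the least index attaining $F^+(x)$, and let $E_q=\{x:q(x)=q\}$. Put $Q=D^4$. We claim that there are polynomials $\beta_0,\dots,\beta_K$ of degree less than $Q$ with
$$
\beta_q\ge0,\qquad\sum_q\beta_q=1,\qquad\sum_q\int_{E_q}\beta_q\,d\mu\ge\tfrac12. \tag{9}
$$

In the Walsh case take $\beta_q=\mathbf 1_{E_q}$. On $\mathbb T$ take $\beta_q=\mathbf 1_{E_q}*\Phi$, where $\Phi$ is the Fejér kernel of degree $Q-1$. Only the last property needs checking. For $q\ne q'$, the function $\operatorname{Re}(S_qF-S_{q'}F)$ is a nonzero trigonometric polynomial of degree at most $D$. These polynomials have at most $2D^3$ zeros in total, and $q(x)$ is constant between consecutive zeros. Hence, for large $D$,
$$
\begin{aligned}
1-\sum_q\int_{E_q}\beta_q\,d\mu&=\int\Phi(t)\,\mu\{x:q(x)\ne q(x-t)\}\,dt\\
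&\le2D^3\int_{-1/2}^{1/2}|t|\Phi(t)\,dt\le\frac{CD^3\log Q}{Q}\le\frac12 .
\end{aligned}
$$
This proves (9).

Theorem 1 gives a block sequence $H=(h_1,\dots,h_D)$ with spectrum in $[1,D]$ such that $|\sum h_j|\le1$ and $\|H^*\|_1\ge c\log D$. Let $T:\mathbb G\to\mathbb G$ be the dilation or coordinate shift for which $\chi_n\circ T=\chi_{D^6n}$. For $\theta\in\mathbb G$ and $|\zeta|=1$ define
$$
g_{q,j}(x)=\alpha\,\zeta\,\chi_{2Qq}(x)\,\beta_q(x)\,h_j(Tx+\theta).
$$

The frequencies of $g_{q,j}$ have the form $D^6n+2Qq+r$, with $n$ in the spectrum of $h_j$ and $|r|<Q$. In the Walsh case $r\ge0$, and the three summands occupy disjoint binary digits. Such a frequency determines $n$ and $q$, and it lies in $(D,D^8]$. The new spectra are therefore disjoint from each other and from the old ones. By (9), $|\sum_{q,j}g_{q,j}|\le\alpha$.

Insert $g_{q,1},\dots,g_{q,D}$ immediately after $f_q$, or at the start if $q=0$. For $x\in E_q$,
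$$
\tilde F^+(x)\ge F^+(x)+\operatorname{Re}\sum_{q'<q}\sum_jg_{q',j}(x)+\max_{0\le p\le D}\operatorname{Re}\sum_{j\le p}g_{q,j}(x).
$$
Average over $\zeta$. The middle term has mean zero. Since $\max(0,\operatorname{Re}(\zeta z))$ has mean $|z|/\pi$, the last term has mean at least $\alpha\beta_q(x)H^*(Tx+\theta)/\pi$.

Now average over $\theta$ and integrate in $x$. By (9), the mean gain is at least $\alpha\|H^*\|_1/(2\pi)$. Some pair $(\zeta,\theta)$ achieves this gain. ∎

From now on, $D_k=2^{8^k}$ for $k\ge0$. Thus $D_{k+1}=D_k^8$.

**Proposition 12.** *Let $\alpha_k\ge0$, with $\sum\alpha_k<\infty$ and $\sum8^k\alpha_k=\infty$. There are polynomials $p_k$, with spectrum in $(D_k,D_{k+1}]$ and $\|p_k\|_\infty\le\alpha_k$, such that the Fourier series of the continuous function $\sum p_k$ has a rearrangement whose partial sums have unbounded real parts a.e. If $8^k\alpha_k$ is unbounded, the permutation can be chosen to preserve every interval $(D_k,D_{k+1}]$.*

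*Proof.* Choose finite intervals $I_1<I_2<\cdots$ of large integers with $A_r:=\sum_{k\in I_r}8^k\alpha_k\ge r$. If $8^k\alpha_k$ is unbounded, choose them to be singletons. Put $p_k=0$ for $k\notin\bigcup I_r$.

For each $r$, start from the empty sequence and apply Lemma 11 with $(D,\alpha)=(D_k,\alpha_k)$, for $k\in I_r$ in increasing order. Let $p_k$ be the sum of the blocks inserted at stage $k$. The resulting sequence $F_r$ satisfies $\|F_r^+\|_1\ge cA_r$.

Each partial sum of $F_r$ is a sum, over $k\in I_r$, of partial sums of the blocks inserted at stage $k$. So (1) gives
$$
\|F_r^+\|_2\le C\sum_{k\in I_r}\alpha_k\log D_{k+1}\le CA_r.
$$
By (2), $F_r^+\ge cr$ on a set $\Omega_r$ of measure at least $c$.

Translate each $F_r$, together with its polynomials $p_k$, by an independent uniform $\theta_r\in\mathbb G$. For fixed $x$, the events $x+\theta_r\in\Omega_r$ are independent. By the second Borel–Cantelli lemma and Fubini's theorem, we can fix the $\theta_r$ so that infinitely many of these events occur for almost every $x$.

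Order the indices in $\bigcup_{k\in I_r}(D_k,D_{k+1}]$ according to $F_r$, with unused indices last, and fix all other indices. For almost every $x$, the real parts of the partial sums then have increments at least $cr$ for infinitely many $r$. ∎

## 7. Proofs of Theorems 2 and 3

We recall Tandori's sufficient condition. Let $\Delta_k$ be the part of a series with $D_k<|n|\le D_{k+1}$. Every rearrangement converges a.e. provided that
$$
\sum_k8^k\|\Delta_k\|_2<\infty. \tag{10}
$$
Indeed, fix an ordering, and let $M_k$ be the maximal partial sum of $\Delta_k$ in the induced order. By (1) and (10), $\sum M_k<\infty$ a.e. At each such point the series converges, by dominated convergence in $k$.

*Proof of Theorem 2(a).* Sufficiency is the Menshov–Rademacher theorem [8].

Suppose that $\liminf w(n)/\log^2n=0$. By monotonicity, $\liminf w(D_{k+1})/64^k=0$. Choose $1\le k_1<k_2<\cdots$ with $w(D_{k_r+1})\le16^{-r}64^{k_r}$. Put $\alpha_{k_r}=2^r8^{-k_r}$, and $\alpha_k=0$ for all other $k$.

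Proposition 12 gives a series $\sum b_j\chi_{\sigma(j)}$ with a.e. unbounded partial sums, where $\sigma$ preserves each interval $(D_k,D_{k+1}]$. Its coefficients satisfy
$$
\sum_j|b_j|^2w(j)\le\sum_k\alpha_k^2w(D_{k+1})\le\sum_r4^{-r}<\infty .\qquad∎
$$

*Proof of Theorem 2(b).* We have $\sum_{D_k<n\le D_{k+1}}\frac{\log n}n\asymp64^k$. Since $w$ is monotone, the stated condition is equivalent to $\sum64^k/w(D_k)<\infty$. If it holds and $\sum|a_n|^2w(n)<\infty$, then Cauchy–Schwarz gives (10).

If it fails, put $t_k=64^k/w(D_{k+1})$ and $s_k=t_0+\dots+t_k$, so that $s_k\to\infty$. By the Abel–Dini theorem, $\sum t_k/s_k=\infty$ and $\sum t_k/s_k^2<\infty$. Apply Proposition 12 with $\alpha_k=8^{-k}t_k/s_k\le8^{-k}$. The resulting series has a rearrangement with a.e. unbounded partial sums, while
$$
\sum_n|a_n|^2w(n)\le\sum_k\alpha_k^2w(D_{k+1})=\sum_k\frac{t_k}{s_k^2}<\infty .\qquad∎
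$$

**Remark.** Since the real parts diverge, we also obtain counterexamples among real Walsh series and among series $\sum\rho_n\cos(2\pi nx+\varphi_n)$. Both conditions in Theorem 2 are unchanged if $w(n)$ is replaced by $w(2n+1)$. The theorem therefore also holds for the full real and complex trigonometric systems in their usual enumerations.

*Proof of Theorem 3.* Put $\omega_k=\omega(1/D_k)$. By monotonicity, the integral converges if and only if $\sum8^k\omega_k<\infty$. For $f\in H^\omega$, Jackson's theorem gives $\|\Delta_k\|_2=O(\omega_k)$. So convergence of the integral implies (10).

Suppose that the integral diverges, and let $\alpha_k=\omega_{k+2}-\omega_{k+3}$. Then $\sum\alpha_k<\infty$, and
$$
\sum_k8^k\alpha_k\ge\frac78\sum_k\alpha_k\sum_{i\le k}8^i=\frac78\sum_i8^i\omega_{i+2}=\infty .
$$
Take $f=\operatorname{Re}\sum p_k$, with $p_k$ from Proposition 12. It remains to check that $f\in H^\omega$, and it suffices to consider small increments.

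Let $1/D_{j+1}<\delta\le1/D_j$ with $j\ge1$. By Bernstein's inequality,
$$
|f(x+\delta)-f(x)|\le2\pi\delta\sum_{k\le j-2}D_{k+1}\alpha_k+2\sum_{k\ge j-1}\alpha_k .
$$
The second term equals $2\omega_{j+1}\le2\omega(\delta)$. For $k\le j-2$ we have $\delta\le1/D_{k+2}$, so subadditivity gives $\alpha_k\le\omega_{k+2}\le2\omega(\delta)/(\delta D_{k+2})$. The first term is thus at most $4\pi\omega(\delta)\sum_kD_{k+1}/D_{k+2}\le C\omega(\delta)$. ∎

## 8. Proofs of Theorems 4 and 5

For Theorem 4 we use the following result.

**Lemma (Lewko [9, Lemma 8]).** *Let $p_1,\dots,p_m$ be an ordering of $\mathbb F_2^s$, where $m=2^s\ge2$, and let $d\ge Cm^2\log m$. There is a permutation $\sigma$ of $\mathbb F_2^d$ such that, for every ordering $\tau$ of $\mathbb F_2^d$, the image of $p_1,\dots,p_m$ under some affine injection is a subsequence of $\tau$ or of $\sigma\circ\tau$.*

*Proof of Theorem 4.* (a) Take the largest $s$ allowed by the lemma, so that $s\asymp\log d\asymp\log\log N$. Apply Theorem 1 to Walsh polynomials of degree $2^s-1$, and pass to the real or imaginary part. This gives an ordering $(p_j)$ of $\mathbb F_2^s$ and real coefficients with $\sum b_j^2\le1$, whose maximal sum is at least $cs$ on a set of measure at least $c$.

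With $\sigma$ from the lemma, use Lewko's two-copy system on $\mathbb F_2^d\times\{0,1\}$:
$$
\phi_\xi(x,0)=(-1)^{\xi\cdot x},\qquad\phi_\xi(x,1)=(-1)^{\sigma(\xi)\cdot x}\qquad(\xi\in\mathbb F_2^d).
$$
In any ordering, one of the two copies contains an affine image of $(p_j)$ in the correct order. Put the coefficients $b_j$ on these functions and zero elsewhere. An affine injection of frequencies preserves the distribution of the maximal sum, and the copy has measure $\frac12$. This proves (a).

(b) Suppose that the lower limit is positive. Bourgain's theorem [3] says that $N$ orthonormal functions bounded by $A$ can be ordered so that their maximal partial sum operator has norm at most $C_A\log\log N$ from $\ell^2$ to $L^2$. Apply it within each block $2^d\le n<2^{d+1}$.

If $\sum|a_n|^2w(n)<\infty$, the block sums $f_d$ satisfy $\sum\|f_d\|_2^2\log^2d<\infty$. Then $\sum f_d$ converges a.e. by the Menshov–Rademacher theorem. The maximal sums within the blocks have square-summable $L^2$ norms, so they tend to zero a.e. Hence the rearranged series converges a.e.

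Conversely, place the systems from (a) on independent probability spaces, and multiply each system by its own independent random sign. Index the $d$-th system by $2^d\le n<2^{d+1}$, and use independent signs for the finitely many initial indices. This gives a $\{\pm1\}$-valued orthonormal system.

Suppose that the lower limit is zero, and fix $\tau$. We can choose $d_1<d_2<\cdots$ such that $w(2^{d_r+1})\le16^{-r}\log^2d_r$, and such that $\tau$ lists all of system $d_r$ before any of system $d_{r+1}$. On system $d_r$ use the coefficients from (a) for the induced order, multiplied by $2^r/\log d_r$. Set all other coefficients equal to zero.

Then $\sum a_n^2w(n)\le\sum4^{-r}<\infty$. The partial sums have increments at least $c2^r$ on independent events of probability at least $c$. By the Borel–Cantelli lemma they are unbounded a.e. ∎

*Proof of Theorem 5.* Take the real or imaginary part in Proposition 8 and linearize the maximum. We obtain an ordering $\xi_1,\dots,\xi_N$ of $X=\mathbb F_2^n$, real coefficients with $\sum a_j^2\le1$, signs $\varepsilon(x)$ and indices $q(x)$ such that
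$$
\sum_{x\in X}\varepsilon(x)\sum_{j\le q(x)}a_j(-1)^{\xi_j\cdot x}\ge cnN .
$$
Interchanging the sums and applying Cauchy–Schwarz gives
$$
\frac1N\sum_{j=1}^N\Big|\sum_{x:\,q(x)\ge j}\varepsilon(x)(-1)^{\xi_j\cdot x}\Big|^2\ge c^2n^2N .
$$
Enumerate $X$ as $x_1,\dots,x_N$ with $q(x_l)$ nonincreasing. Each inner sum is then a partial sum of $\sum_l\varepsilon(x_l)(-1)^{x_l\cdot\xi}$, evaluated at $\xi=\xi_j$. So the maximal partial sum of this series has mean square at least $c^2n^2N$.

On $X\times\{0,1\}$ define $\phi_l(\xi,b)=\varepsilon(x_l)^b(-1)^{x_l\cdot\xi}$. These functions are orthonormal. When $b\ne b'$, which happens on half of the product space,
$$
\phi_l(\xi,b)\,\phi_l(\xi',b')=\varepsilon(x_l)(-1)^{x_l\cdot(\xi+\xi')}.
$$
Since $\xi+\xi'$ is uniform on $X$, the theorem follows. ∎

## References

1. S. V. Bochkarev, *On a majorant of the partial sums for a rearranged Walsh system*, Dokl. Akad. Nauk SSSR 239 (1978).
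2. S. V. Bochkarev, *Rearrangements of Fourier–Walsh series*, Math. USSR-Izv. 15 (1980), 259–275.
3. J. Bourgain, *On Kolmogorov's rearrangement problem for orthogonal systems and Garsia's conjecture*, Lecture Notes in Math. 1376, Springer, 1989, 209–250.
4. C. Demeter, *Singular integrals along $N$ directions in $\mathbb R^2$*, Proc. Amer. Math. Soc. 138 (2010).
5. G. A. Karagulyan, *On Weyl multipliers of the rearranged trigonometric system*, Sb. Math. 211:12 (2020); arXiv:2004.01003.
6. G. A. Karagulyan, *On UC-multipliers for multiple trigonometric systems*, arXiv:2601.10360.
7. G. A. Karagulyan and G. A. Melkumyan, *Quantitative estimates for the absolute convergence of wavelet-type series*, arXiv:2604.25442.
8. B. S. Kashin and A. A. Saakyan, *Orthogonal Series*, Amer. Math. Soc., 1989.
9. M. Lewko, *On Kolmogorov's rearrangement problem and Garsia's conjecture*, arXiv:2609.18491.
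10. S. Nakata, *On the unconditional convergence of Walsh series*, Anal. Math. 5 (1979).
11. W. Orlicz, *Zur Theorie der Orthogonalreihen*, Bull. Int. Acad. Polon. Sci. Sér. A (1927).
12. E. M. Stein, *On limits of sequences of operators*, Ann. of Math. 74 (1961), 140–170.
13. K. Tandori, *Über die orthogonalen Funktionen X (unbedingte Konvergenz)*, Acta Sci. Math. (Szeged) 23 (1962).
14. P. L. Ul'yanov, *Solved and unsolved problems in the theory of trigonometric and orthogonal series*, Russian Math. Surveys 19:1 (1964), 1–62.
15. L. G. Valiant, *Completeness classes in algebra*, Proc. 11th ACM Symposium on Theory of Computing (1979), 249–261.
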